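\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\real{{\mathbb R}}
\def\torus{{\mathbb T}}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\II{{\mathcal I}}
\def\M{{\mathcal M}}
\def\OO{{\mathcal O}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\dist{\operatorname{dist}}

\begin{document}
\title[Instability by random itineraries]{Instability of high dimensional
Hamiltonian systems by random itineraries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of $d$ rotators and $n$ pendula coupled by a time-periodic
perturbation of size $\ep$. Delshams, de la Llave and Seara proved that, under
explicit non-degeneracy conditions, any two values of the actions in a domain
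of size one are approximately joined by an orbit. We give a short proof of
this theorem, with no normal forms, KAM tori or recurrence.

The orbit is built in steps. At each step it either stays near the normally
hyperbolic manifold or makes a homoclinic excursion. The choice is random, with
probabilities that depend smoothly on the position. Symplecticity forces the
law of the position to have a bounded density. Consequently the angles can be
averaged in $L^2$, and resonances need no separate treatment.

Three hypotheses of the original theorem are not needed. The orbits follow any
prescribed path in the domain, in time $O(|\log|\ep||/|\ep|)$.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

This paper gives a short proof of instability for the Hamiltonians
\begin{equation}\label{model}
H=h(I)+\sum_{j=1}^n P_j(p_j,q_j)+\ep Q(I,\vp,p,q,t;\ep),
\end{equation}
where $P_j=\pm(\frac12p_j^2+V_j(q_j))$, the action $I$ ranges over an open set
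$\II\subset\real^d$, $\vp\in\torus^d$, and $Q$ has period one in $t$. These
models extend the example of Arnold \cite{Arn64}. The main theorem of Delshams,
de la Llave and Seara \cite{DLS16} says that, under explicit conditions and for
all small $\ep\ne0$, some orbit goes from near $I_-$ to near $I_+$, whatever
the points $I_\pm$ of a fixed domain $\II^*$. We prove it under weaker
conditions (Theorem~\ref{main}).

The difficulty comes from the dynamics on the normally hyperbolic manifold near
$p=q=0$, called the inner dynamics. A homoclinic excursion changes $I$ by
$O(\ep)$, in a direction that depends on $\vp$. Away from resonances one can
wait for a favorable angle. Near a resonance the wait may be very long, and the
inner dynamics itself moves $I$ by much more than $\ep$. In \cite{DLS16}, which
builds on \cite{DLS06,DLS08}, this is overcome by high order averaging and KAM
theory. Primary and secondary tori are constructed near simple resonances and
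joined into transition chains, which go around the multiple resonances.

Two other approaches are close to the present one. Gidea, de la Llave and Seara
\cite{GLS20a} replaced KAM theory by Poincar\'e recurrence of the inner
dynamics; see also \cite{GT17}, and \cite{GLS20b} for the following of paths.
If recurrence fails, they conclude that inner orbits travel far by themselves.
The destination is then not prescribed, so this dichotomy does not by itself
give the theorem of \cite{DLS16}. For $n=1$ and generic perturbations, Treschev
\cite{Tre12} and Davletshin and Treschev \cite{DT18} steer orbits along curves
by excursions spaced at times of order $|\log|\ep||$. They analyze the passage
through a strong resonance separately, and they avoid multiple strong
resonances.

We also use steps of logarithmic length, but we do not try to control each
orbit. We take a random initial point and decide at random whether to make each
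excursion. The probabilities are smooth functions of $(I,\vp)$, chosen so that
the mean change of $I$ over the angles points along the desired path. For a
fixed sequence of decisions, the map from the initial to the final position is
symplectic. We deduce that one step multiplies our bound on the density of the
position by only $1+O(\ep)$. Hence the density stays bounded for the
$O(1/|\ep|)$ steps that we need, and the random orbit cannot concentrate on
resonances. An $L^2$ estimate for the \emph{unperturbed} twist map then shows
that some realization follows the path.

\begin{remark}
Most of the ingredients are borrowed. Lemmas~\ref{form} and~\ref{excursion} are
versions of the symplectic property and of the Melnikov formula for the
scattering map \cite{DLS06,DLS08}. Lemma~\ref{cones} is an inclination lemma.
Coding orbits near a normally hyperbolic manifold by itineraries is classical;
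see \cite{Moe02,GT17}. Random itineraries with a Bernoulli law are used in
\cite{KZZ15,CGK17} to obtain diffusion processes for $d=1$. The use of a
density bound to average through resonances goes back to Anosov \cite{Ano60}
and Kasuga \cite{Kas61}; see \cite{LM88}. What appears to be new is the density
bound for position-dependent itineraries (Lemma~\ref{density}), and its use in
place of the analysis of the inner dynamics.

Apart from textbook facts, the only result we quote without proof is the
persistence of normally hyperbolic manifolds (Theorem~\ref{fenichel}).
\end{remark}

\section{Notation, assumptions and results}

\subsection{Some notation}
We write $\torus=\real/\mathbb Z$, $z=(p,q)$ and $\omega=\nabla h$. Each $q_j$
ranges over a line or a circle. The symplectic form is
$\Omega=dI\wedge d\vp+dp\wedge dq$, so that $\dot I=-\ep\,\partial_\vp Q$.
For $x=(I,\vp)$ and real $t$ we put
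\[
I(x)=I,\qquad R^tx=(I,\vp+t\omega(I)),\qquad Q_0(x,z,t)=Q(I,\vp,z,t;0).
\]

\subsection{Regularity and hyperbolicity}
We keep the first two assumptions of \cite{DLS16}.
\begin{itemize}
\item[{\bf H1}] The functions $h,V_j,Q$ are $C^r$, with $r$ large enough.
\item[{\bf H2}] Each $V_j$ has a non-degenerate maximum at $0$, and the flow of
$P_j$ has an orbit $z_j^*(t)$ homoclinic to the origin.
\end{itemize}
For $\tau\in\real^n$ let $z^*(\tau)=(z_1^*(\tau_1),\dots,z_n^*(\tau_n))$. For
real $t$, the vector $\tau+t$ has components $\tau_j+t$. Only a neighborhood of
the closure of $z^*(\real^n)$ will be used.

\subsection{Non-degeneracy assumptions}
The Melnikov potential is
\begin{equation}\label{potential}
L(\tau,x)=-\int_{-\infty}^{\infty}
\big[Q_0(R^tx,z^*(\tau+t),t)-Q_0(R^tx,0,t)\big]\,dt .
\end{equation}
The first order changes of action that excursions can produce at $I$ form the
set
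\[
\V(I)=\{\partial_\vp L(\tau,I,\vp):\ \partial_\tau L(\tau,I,\vp)=0,\
\det\partial^2_\tau L(\tau,I,\vp)\ne0\}.
\]
Let $G$ be the set of $I\in\II$ for which:
\begin{itemize}
\item[{\bf G1}] $\det D^2h(I)\neq0$;
\item[{\bf G2}] $0$ is an interior point of the convex hull of $\V(I)$.
\end{itemize}
Condition {\bf G2} is witnessed by finitely many vectors of $\V(I)$, and
non-degenerate critical points persist. Hence $G$ is open.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Assume {\bf H1} and {\bf H2}. Let $\II^*$ be a compact subset of the closure of
a connected component of $G$. For every $\delta>0$ there is $\ep_0>0$ with the
following property. If $0<|\ep|<\ep_0$ and $I_\pm\in\II^*$, then
\eqref{model} has an orbit such that, for some $t_+>0$,
\[
|I(0)-I_-|<\delta,\qquad |I(t_+)-I_+|<\delta .
\]
\end{theorem}

Let us check that this contains the main theorem of \cite{DLS16}. There
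$\II^*$ is a compact connected domain on which hypotheses {\bf H1}--{\bf H8}
hold (we use the labels of the arXiv version).

Hypothesis {\bf H3} says that $\omega$ is a diffeomorphism, which gives
{\bf G1}. Hypothesis {\bf H7} provides a smooth branch $\tau^*$ of
non-degenerate critical points of $L(\cdot,x)$. (The potential in \cite{DLS16}
also depends on an initial time, which a shift of the integration variable sets
to zero.) The reduced function $\mathcal L^*(x)=L(\tau^*(x),x)$ satisfies
$\partial_\vp\mathcal L^*(x)=\partial_\vp L(\tau^*(x),x)\in\V(I)$.

Hypothesis {\bf H8} is a list of conditions on $\mathcal L^*$. Both in the
non-resonant region and at the resonances, the list includes the requirement
that $\mathcal L^*(I,\cdot)$ have non-degenerate critical points. This
requirement is also stated separately as {\bf H8$'$}, and the heteroclinic
connections of \cite{DLS16} are found near these points. By the inverse
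function theorem it implies that $\V(I)$ contains a neighborhood of $0$, which
gives {\bf G2}.

Thus $\II^*$ lies in one component of $G$. Since Theorem~\ref{main} allows the
closure, nothing changes if the conditions are imposed only off the sets of
codimension two that are removed in \cite{DLS16}. We do not use the rest of
{\bf H8}, nor {\bf H4} (that $Q$ be a trigonometric polynomial), nor {\bf H5}
and {\bf H6} (conditions at the resonances).

We will prove the following stronger statement.

\begin{theorem}\label{path}
Assume {\bf H1} and {\bf H2}. Let $\gamma:[0,1]\to G$ be continuous and let
$\delta>0$. There are $\ep_0,C>0$ such that, for $0<|\ep|<\ep_0$, the system
\eqref{model} has an orbit satisfying
\[
|I(t)-\gamma(t/t_+)|<\delta\quad\text{for }0\le t\le t_+,
\qquad\text{where }\ 0<t_+\le C\,\frac{|\log|\ep||}{|\ep|}.
\]
\end{theorem}

To deduce Theorem~\ref{main}, choose finitely many points of the component so
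that every point of $\II^*$ is within $\delta/2$ of one of them. Join each
ordered pair by a path in $G$, and apply Theorem~\ref{path} with $\delta/2$ to
these finitely many paths.

\begin{remark}
The path may cross resonances of any multiplicity, or run along them. Besides
their main theorem, the authors of \cite{DLS16} state a refinement in which
paths that avoid certain sets of codimension two are followed with error
$O(|\ep|^{1/2})$. We do not claim that rate. The error in Theorem~\ref{path},
as in their main theorem, is an arbitrary $\delta$ fixed before $\ep$.
\end{remark}

\section{Proof of Theorem~\ref{path}}

Approximating $\gamma$ by a polygonal path, we may assume that it is Lipschitz.
Let $\Gamma_m$ be the closed $m\delta$-neighborhood of its image. Reducing
$\delta$, we assume $\Gamma_4\subset G$.

Multiply $Q$ by a smooth function of $I$ that equals $1$ on $\Gamma_2$ and
vanishes outside $\Gamma_3$. Multiply $h$ by one that equals $1$ near
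$\Gamma_3$ and vanishes outside $\Gamma_4$. We can now regard $I$ as a point of
a large torus, so that $x=(I,\vp)$ ranges over a compact torus $A$. The orbit we
construct has its actions in $\Gamma_1$, so it is an orbit of the original
system.

Let $f$ be the time-one map. From now on $\ep\neq0$ is small. The constants $C$
and the symbols $O$ and $o$ (as $\ep\to0$) depend only on $H$, $\gamma$ and
$\delta$.

\subsection{First step: normal hyperbolicity}
For $\ep=0$ we have $f=R\times\psi$, where $R=R^1$ and $0$ is a hyperbolic
fixed point of $\psi$. Since $\|DR^t\|=O(1+|t|)$, the manifold $A\times\{0\}$
is normally hyperbolic to every order. The classical theory, with $\ep$ as an
additional central variable, gives the following.

\begin{theorem}[\cite{Fen71,Fen74,Fen77,HPS77}]\label{fenichel}
If $r$ is large and $\ep$ is small, $f$ has an invariant manifold $\Lambda$,
which is a graph over $A$. Its local stable and unstable manifolds are
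invariantly fibered by the local strong stable and unstable manifolds of its
points. The manifold $\Lambda$ and these fibers, written as graphs over the
stable and unstable spaces of $D\psi(0)$, are $C^3$ jointly in the base point,
the fiber variable and $\ep$.
\end{theorem}

Let $\sigma(x)$ be the point of $\Lambda$ over $x$. Let $\sigma^u(x,u)$ and
$\sigma^s(x,s)$ parameterize its fibers, with $u,s\in\real^n$ taken in
eigenbases of $D\psi(0)$. The map
$\sigma^u(x,u)+\sigma^s(x,s)-\sigma(x)$ defines coordinates $(x,u,s)$ near
$\Lambda$, of class $C^3$ jointly with $\ep$. For $\ep=0$ we have $x=(I,\vp)$,
and $(u,s)$ depends only on $z$. For every $\ep$ we have $x=(I,\vp)$ on
$\Lambda=\{u=s=0\}$, and we identify $\Lambda$ with $A$.

Let $g=f|_\Lambda$. Invariance of the fibers means that
\begin{equation}\label{fibers}
f(x,0,s)=(gx,0,\bar s),\qquad f(x,u,0)=(gx,\bar u,0).
\end{equation}
Since $z=O(\ep)$ on $\Lambda$, Hamilton's equations give $g=R+O(\ep)$ and
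\begin{equation}\label{inner}
I(gx)=I(x)-\ep\int_0^1\partial_\vp Q_0(R^tx,0,t)\,dt+O(\ep^2).
\end{equation}

Fix $\lambda<1$ larger than the stable eigenvalues of $D\psi(0)$. Fix
$\kappa>1$ with $\kappa^2\lambda<1$, and $\mu\in(\kappa\lambda,1)$. By giving a
large weight to the $I$ directions, choose a flat metric on $A$ in which
$\|DR^{\pm1}\|<\kappa$. We work in the box
\[
\B=\{(x,u,s):x\in A,\ |u|<\rho,\ |s|<\rho\},
\]
where $\rho<1$ is small and independent of $\ep$.

For a pair of points, $\Delta x,\Delta u,\Delta s$ are the distances between
their coordinates. For a tangent vector, they are the norms of its components.
\emph{All the estimates for pairs below hold for tangent vectors too, with the
same proofs.} Bars denote coordinates of images.

By \eqref{fibers}, the derivatives of $\bar u$ in $(x,s)$ are $O(|u|)$, and the
derivatives of $(\bar x,\bar s)$ in $u$ are $O(|s|)$. So, for small $\rho$ and
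$\ep$, points of $\B$ satisfy $|\bar u|\ge\lambda^{-1}|u|$ and
$|\bar s|\le\lambda|s|$. Pairs of points of $\B$ satisfy
\begin{equation}\label{local}
\begin{aligned}
\Delta\bar u&\ge\lambda^{-1}\Delta u-C\max(|u|,|u'|)\,(\Delta x+\Delta s),\\
\Delta\bar x+\Delta\bar s&\le\kappa(\Delta x+\Delta s)
+C\max(|s|,|s'|)\,\Delta u ,
\end{aligned}
\end{equation}
with $C$ independent of $\rho$. The same holds for $f^{-1}$, with $u$ and $s$
exchanged. We take $\rho$ so small that
$\kappa+C\rho\le\mu(\lambda^{-1}-C\rho)$.

Call a pair \emph{$u$-narrow} if $\Delta x+\Delta s\le\ep^2\Delta u$, and
\emph{$u$-wide} if $\Delta x+\Delta s\le\ep^{-2}\Delta u$. Every $u$-narrow
pair is $u$-wide. Define \emph{$s$-narrow} and \emph{$s$-wide} by exchanging
$u$ and $s$. Let $T_0=O(|\log|\ep||)$ be the least integer with
$\mu^{T_0}\le\ep^4$.

\begin{lemma}\label{cones}
Suppose that two orbits of $f$ lie in $\B$ at the times $0,\dots,m$, where
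$m\ge T_0$. If they are $u$-wide at time $0$, they are $u$-narrow at time $m$.
If they are $s$-wide at time $m$, they are $s$-narrow at time $0$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first claim. Both orbits satisfy
$|u_t|\le\rho\lambda^{m-t}$ and $|s_t|\le\rho\lambda^t$. Put
$a_t=\Delta x_t+\Delta s_t$ and $b_t=\Delta u_t$. We show by induction that
$a_t\le\ep^{-2}\mu^tb_t$. If this holds at $t<m$, then
$\lambda^{m-t}a_t\le\ep^{-2}\mu^mb_t\le b_t$, and \eqref{local} gives
\[
b_{t+1}\ge(\lambda^{-1}-C\rho)\,b_t,\qquad
a_{t+1}\le(\kappa+C\rho)\,\ep^{-2}\mu^tb_t .
\]
So it holds at $t+1$. At $t=m$ it gives $a_m\le\ep^2b_m$.
\end{proof}

Let $\Omega_\Lambda=dI\wedge d\vp+O(\ep^2)$ be the restriction of $\Omega$ to
$\Lambda$. The volume that it defines on $A$ has density between $1/2$ and $2$
with respect to Lebesgue measure.

\begin{lemma}\label{form}
On $\B\cap\{u=0\}$ and on $\B\cap\{s=0\}$, the form $\Omega$ is the pull-back of
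$\Omega_\Lambda$ by the coordinate $x$.
\end{lemma}

\begin{proof}
On $\{u=0\}$, let $\Theta$ be the difference of the two forms. By
\eqref{fibers} it is invariant under $f$, and it vanishes on pairs of vectors
tangent to $\Lambda$. Along a forward orbit we have $|s_t|\le\lambda^t$. A
vector tangent to $\{u=0\}$ satisfies
$\Delta x_{t+1}\le\kappa\Delta x_t$ and
$\Delta s_{t+1}\le\lambda\Delta s_t+C\lambda^t\Delta x_t$. Hence
$\Delta x_t=O(\kappa^t)$ and $\Delta s_t=O(t\kappa^t\lambda^t)$. The value of
$\Theta$ on two such vectors is therefore $O(t\kappa^{2t}\lambda^t)$, which
tends to $0$. So $\Theta=0$. For $\{s=0\}$ use $f^{-1}$.
\end{proof}

A \emph{disc} is a $C^1$ graph $D=\{(x(u),u,s(u)):|u|<\rho\}$ on which
$|s|<\ep^2$ and whose tangent vectors are $u$-narrow. Any two of its points
form a $u$-narrow pair. Its \emph{base point} is $x(0)$. The $x$ coordinate of
every point of $D$ is within $\ep^2$ of the base point.

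\subsection{Second step: homoclinic excursions}

\begin{lemma}\label{excursion}
Let $I^0\in\Gamma_1$ and $\xi\in\V(I^0)$. There are an integer $N\ge1$, open
balls $\OO'\Subset\OO\subset A$ centered at a point $x^0=(I^0,\vp^0)$, an open
ball $\U\Subset\{|u|<\rho\}$, and a $C^1$ function
$v:\overline\OO\to\real^d$ with $v(x^0)=\xi$, all independent of $\ep$, with
the following properties. Put $\E=\OO\times\U\times\{|s|<\ep^2\}$ and write
$f^N(x,u,s)=(\bar x,\bar u,\bar s)$.
\begin{itemize}
\item[a)] On $\E$ we have $|\bar u|,|\bar s|<\rho/2$. A $u$-narrow pair in $\E$
has a $u$-wide image. A pair in $\E$ with an $s$-narrow image is $s$-wide.
\item[b)] Let $D$ be a disc with base point $x\in\OO'$. The subset of $D\cap\E$
where $|\bar u|\le\ep^2$ is compact, and it contains a point with $\bar u=0$.
At that point
\begin{equation}\label{kick}
\bar x=g^Nx+O(\ep),\qquad I(\bar x)=I(g^Nx)+\ep v(x)+o(\ep).
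\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Write $\xi=\partial_\vp L(\tau^0,x^0)$, where $\tau^0$ is a non-degenerate
critical point of $L(\cdot,x^0)$. Continue it to a branch $\tau^*(x)$, and put
$v(x)=\partial_\vp L(\tau^*(x),x)$. For integers $m$ we have
$L(\tau-m,R^{-m}x)=L(\tau,x)$. We may therefore assume that all the components
of $\tau^0$ are very negative. Then, for $\ep=0$ and $\tau$ near $\tau^0$, the
point $(x,z^*(\tau))$ lies in $\B$ and has coordinates $(x,u(\tau),0)$. The map
$\tau\mapsto u(\tau)$ is a local diffeomorphism.

Choose $N$ so that $z^*(\tau^0+N)$ lies on the local stable manifold, with
$|s|<\rho/3$. Near $(x^0,u(\tau^0),0)$, the function $\bar u$ vanishes when
$s=0$ and $\ep=0$. Also $\bar x=R^Nx$ when $\ep=0$. By Taylor's formula,
\begin{equation}\label{taylor}
\bar u=\ep\M(x,u)+O(\ep^2+|s|),\qquad \bar x=R^Nx+O(\ep),
\end{equation}
with $\M$ of class $C^2$. The first estimate may be differentiated once in
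$(x,u)$, and the second in $(x,u,s)$.

\emph{The Melnikov computation.} Let $\F$ be one of the functions $I_i$, $P_j$.
Along the flow $\dot\F=\ep\F'$, where
\[
I_i'=-\partial_{\vp_i}Q,\qquad
P_j'=\partial_{q_j}P_j\,\partial_{p_j}Q-\partial_{p_j}P_j\,\partial_{q_j}Q .
\]
Take $\zeta=(x,u(\tau),0)$, with $f^N\zeta=(\bar x,\bar u,\bar s)$, and put
$\zeta^+=(\bar x,0,\bar s)$. The orbit of $\zeta$ approaches that of
$x\in\Lambda$ in the past. The orbit of $\zeta^+$, started at time $N$,
approaches that of $\bar x\in\Lambda$ in the future. Both convergences are
exponential, uniformly in $\ep$. Integrate the difference of the values of
$\dot\F$ along the first two orbits over $(-\infty,N]$, and along the last two
over $[N,\infty)$. Adding, and using dominated convergence, we get uniformly in
$(x,\tau)$
\begin{multline}\label{melnikov}
\F(f^N\zeta)-\F(\zeta^+)+\F(\bar x)-\F(g^Nx)\\
=\ep\int_{-\infty}^\infty
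\big[\F'(R^tx,z^*(\tau+t),t;0)-\F'(R^tx,0,t;0)\big]\,dt+o(\ep).
\end{multline}
The integral is $\partial_{\vp_i}L(\tau,x)$ for $\F=I_i$, and
$\partial_{\tau_j}L(\tau,x)$ for $\F=P_j$.

For $\F=I_i$, the first difference in \eqref{melnikov} is
$O(|\ep||\bar u|)=O(\ep^2)$, because $I$ does not depend on $u$ when $\ep=0$.
Therefore
\begin{equation}\label{action}
I(\bar x)-I(g^Nx)=\ep\,\partial_\vp L(\tau,x)+o(\ep).
\end{equation}
For $\F=P_j$, the second difference is $O(\ep^2)$, because $dP_j(0)=0$.
Dividing by $\ep$ and letting $\ep\to0$, we obtain
\[
E(\tau)\,\M(x,u(\tau))=\partial_\tau L(\tau,x).
\]
Here $E(\tau)$ is the matrix $\partial_u(P_1,\dots,P_n)$ at $z^*(\tau+N)$, for
$\ep=0$. It is invertible, since the $dP_j$ are independent at that point and
vanish on the tangent space of $\{u=0\}$. Consequently $\M(x,\cdot)$ vanishes
at $u^*(x)=u(\tau^*(x))$, and $J=\partial_u\M(x^0,u^*(x^0))$ is invertible.

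Choose small balls $\U$ around $u^*(x^0)$ and $\OO$ around $x^0$ such that
$\|J^{-1}\partial_u\M-\mathrm{Id}\|\le1/4$ on $\OO\times\U$,
$u^*(\OO)\Subset\U$, and $|\bar u|,|\bar s|<\rho/2$ on $\E$. Let $\OO'$ have
the same center as $\OO$ and half its radius.

\emph{Proof of a).} For a pair in $\E$ put
$\Delta=\Delta x+\Delta u+\Delta s$. The set $\E$ is convex, so \eqref{taylor}
gives
\[
|\ep|\Delta u\le C(\Delta\bar u+|\ep|\Delta x+\Delta s),\qquad
\Delta x\le C(\Delta\bar x+|\ep|\Delta).
\]
Hence
\[
\Delta\le C\min(\Delta x,\Delta\bar x)+C|\ep|^{-1}(\Delta s+\Delta\bar u).
\]
We also have $\Delta\bar x+\Delta\bar u+\Delta\bar s\le C\Delta$. If the pair
is $u$-narrow, then $\Delta x+\Delta s\le\ep^2\Delta$. It follows that
$\Delta\le C|\ep|^{-1}\Delta\bar u$, so the image is $u$-wide. If the image is
$s$-narrow, then $\Delta\bar x+\Delta\bar u\le C\ep^2\Delta$. It follows that
$\Delta\le C|\ep|^{-1}\Delta s$, so the pair is $s$-wide.

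\emph{Proof of b).} Along $D$, the function $u\mapsto\bar u/\ep$ is
$O(\ep)$-close to $\M(x,\cdot)$ in $C^1(\U)$. So the map
$u\mapsto u-J^{-1}\bar u/\ep$ has Lipschitz constant at most $1/2$ on $\U$, and
it moves $u^*(x)$ by $O(\ep)$. It thus has a fixed point, where $\bar u=0$.
Moreover, every point with $|\bar u|\le\ep^2$ has $u=u^*(x)+O(\ep)$, far from
$\partial\U$. This proves compactness. Finally, the point with $\bar u=0$ is
$O(\ep^2)$-close to a point $(x,u(\tau),0)$ with $\tau=\tau^*(x)+O(\ep)$. So
\eqref{kick} follows from \eqref{taylor} and \eqref{action}.
\end{proof}

We now choose the excursions to be used, and their probabilities. This is the
only place where {\bf G2} enters.

\begin{lemma}\label{weights}
There are finitely many sets of data $(N_i,\OO_i',\E_i,v_i)$, $1\le i\le\nu$,
given by Lemma~\ref{excursion}, and there is $e_0>0$, with the following
property. For each $e\in\real^d$ with $|e|\le e_0$ there are functions
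$a_i^e\ge0$ on $A$, compactly supported in $\OO_i'\cap\{I\in\Gamma_2\}$, such
that $\|a_i^e\|_{C^1}\le C$, $\sum_ia_i^e\le1$ and
\begin{equation}\label{mean}
\sum_i\int_{\torus^d}a_i^e\,v_i\,d\vp=e\qquad\text{for all }I\in\Gamma_1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $I^0\in\Gamma_1$. By {\bf G2}, there are finitely many
$\xi_i\in\V(I^0)$ which span $\real^d$ and satisfy $\sum c^0_i\xi_i=0$ with all
$c_i^0>0$. Apply Lemma~\ref{excursion} to each of them. Take smooth functions
$\beta_i(\vp)\ge0$ of integral one, concentrated near the corresponding angles
$\vp^0$. For $I$ in a small neighborhood of $I^0$, the matrix $V(I)$ with
columns $\int\beta_iv_i\,d\vp$ is as close as we wish to the matrix with
columns $\xi_i$. So for small $|e|$ the vector
\[
c(I,e)=c^0+V^{\top}(VV^{\top})^{-1}(e-Vc^0)
\]
has positive entries, and it solves $Vc=e$. The functions
$c_i(I,e)\beta_i(\vp)$ satisfy \eqref{mean} near $I^0$.

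Cover $\Gamma_1$ by finitely many such neighborhoods inside $\Gamma_2$, and
multiply by a partition of unity in $I$. Finally, multiply all the functions
and $e$ by one small constant, to obtain $\sum_ia_i^e\le1$.
\end{proof}

\subsection{Third step: orbits with a prescribed itinerary}
We add the symbol $0$, which stands for making no excursion, and put $N_0=0$,
$\OO_0'=A$, $\E_0=\B\cap\{|s|<\ep^2\}$ and $v_0=0$. Let $N=\max N_i$ and
$T=T_0+N$.

A point \emph{makes a step of type $i$} if it lies in $\E_i$ and its iterates
at the times $N_i,\dots,T$ lie in $\B$. This is an open condition. By
Lemmas~\ref{cones} and~\ref{excursion}\,a), two points that make steps of the
same type have these properties:
\begin{itemize}
\item[(U)] if they are $u$-narrow at time $0$, they are $u$-narrow at time $T$;
\item[(S)] if they are $s$-wide at time $T$, they are $s$-wide at time $0$.
\end{itemize}
The effect of the inner dynamics on the action during one step is measured by
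\[
B(x)=-\int_0^T\partial_\vp Q_0(R^tx,0,t)\,dt .
\]

\begin{lemma}\label{step}
Let $D$ be a disc with base point $x\in\OO_i'$. The set of points of $D$ that
make a step of type $i$ is mapped by $f^T$ onto a disc $D^i$. The base point
$x'$ of $D^i$ satisfies
\begin{equation}\label{recursion}
x'=R^Tx+O(|\ep|T^2),\qquad I(x')=I(x)+\ep v_i(x)+\ep B(x)+o(\ep).
\end{equation}
\end{lemma}

\begin{proof}
On this open subset of $D$, let $\pi$ be the coordinate $u$ at time $T$. By
(U), $\pi$ is injective and has invertible derivative. So its range is open.
The range contains $0$: take the point with $u=0$ if $i=0$, and the point given
by Lemma~\ref{excursion}\,b) otherwise.

The range is also closed in $\{|u|<\rho\}$. Indeed, these orbits satisfy
$|u_t|\le\lambda^{T-t}|u_T|$ and $|s_t|<\rho/2$ for $N_i\le t\le T$. In
particular $|u_{N_i}|\le\ep^4$. So their initial points stay in a compact subset
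of $D\cap\E_i$, by Lemma~\ref{excursion}\,b) if $i\ne0$. If a sequence of
values of $\pi$ converges in $\{|u|<\rho\}$, any limit of the corresponding
initial points therefore makes a step of type $i$.

Hence $\pi$ is onto, and the image is a $C^1$ graph over $\{|u|<\rho\}$. It is
a disc by (U) and because $|s_T|\le\ep^4$.

The orbit with $u_T=0$ lies in $\{u=0\}$ from time $N_i$ on. By \eqref{fibers},
$x'=g^{T-N_i}\bar x$, where $\bar x=x$ if $i=0$, and $\bar x$ satisfies
\eqref{kick} otherwise. In the sequence
\[
x,\ gx,\ \dots,\ g^{N_i-1}x,\ \bar x,\ g\bar x,\ \dots,\ x'
\]
each term is $O(\ep)$-close to the image under $R$ of the previous one. So the
action varies by $O(|\ep|T)$, and the term of index $t$ is
$R^tx+O(|\ep|T^2)$. Now add up \eqref{inner} along the sequence, and use
\eqref{kick}. This gives \eqref{recursion}, since $\ep^2T^3=o(\ep)$.
\end{proof}

An \emph{itinerary} is a word $w=(w_0,\dots,w_{k-1})$ in the symbols
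$0,\dots,\nu$. We write $w|j$ for its first $j$ letters. Given $x_0\in A$, start
with the disc $D_\emptyset(x_0)=\{(x_0,u,0):|u|<\rho\}$. Define
$D_{wi}(x_0)=D_w(x_0)^i$ whenever the base point of $D_w(x_0)$ is in $\OO_i'$.
Let $U_w$ be the set of $x_0$ for which $D_w(x_0)$ is defined, and let
$X_w(x_0)$ be its base point.

The point of $D_w(x_0)$ with $u=0$ is the end of a true orbit segment of length
$kT$, which we call \emph{the orbit of $(w,x_0)$}. It starts at a point
$(x_0,u_0,0)$ and makes steps of types $w_0,\dots,w_{k-1}$. At time $jT$ it
lies on $D_{w|j}(x_0)$. Since $\dot I=O(\ep)$, it satisfies
\begin{equation}\label{true}
I(t)=I(X_{w|j}(x_0))+O(|\ep|T)\qquad\text{for }jT\le t\le(j+1)T .
\end{equation}

\begin{prop}\label{itineraries}
Let $w,w'$ be itineraries of any length $k$.
\begin{itemize}
\item[a)] The set $U_w$ is open. The map $X_w$ is injective and $C^1$, and it
preserves $\Omega_\Lambda$.
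\item[b)] Let $0\le j<k$. If $X_w(x_0)=X_{w'}(x_0')$ and $w_l=w_l'$ for all
$l>j$, then
\[
\dist\big(X_{w|j}(x_0),X_{w'|j}(x_0')\big)\le C|\ep| ,
\]
with $C$ independent of $k$, $j$ and the itineraries.
\end{itemize}
\end{prop}

\begin{proof}
We begin with b). The orbits of $(w,x_0)$ and $(w',x_0')$ have
$\Delta x=\Delta u=0$ at time $kT$, so they are $s$-wide there. By (S), they
are $s$-wide at time $(j+1)T$. Whatever $w_j$ and $w_j'$ are, both orbits lie
in $\B$ from time $jT+N$ to time $(j+1)T$. By Lemma~\ref{cones} they are
$s$-narrow at time $jT+N$, and so $\Delta x\le2\ep^2$ at that time. During the
preceding $N$ iterates, the coordinate $x$ of each orbit changes by
$R^N+O(\ep)$. Hence $\Delta x=O(\ep)$ at time $jT$. This proves b).

If $w=w'$, then (S) applies all the way back to time $0$, where $\Delta s=0$.
So $x_0=x_0'$, and $X_w$ is injective.

The value $u_0$ solves the equation $u(f^{kT}(x_0,u_0,0))=0$. By (U), the
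derivative of the left side in $u_0$ is invertible. Making a step is an open
condition. So the implicit function theorem and induction on $k$ show that
$U_w$ is open and that $u_0$ and $X_w$ are $C^1$ functions of $x_0$.

Finally, the map $\iota(x_0)=(x_0,u_0(x_0),0)$ takes values in $\{s=0\}$, and
$f^{kT}\circ\iota$ takes values in $\{u=0\}$. By Lemma~\ref{form},
\[
X_w^*\Omega_\Lambda=(f^{kT}\circ\iota)^*\Omega=\iota^*\Omega=\Omega_\Lambda .
\qedhere
\]
\end{proof}

\subsection{Fourth step: choosing the itinerary at random}
We will make $K$ steps, grouped in blocks of length
$\ell=\lceil|\ep|^{-1/4}\rceil$. Let $K$ be the least positive multiple of
$\ell$ with $|\ep|K\ge(1+\operatorname{Lip}\gamma)/e_0$. Thus $K=O(1/|\ep|)$.
For $j$ in the block $b\ell\le j<(b+1)\ell$, put
\begin{equation}\label{velocity}
e(j)=\frac{\gamma((b+1)\ell/K)-\gamma(b\ell/K)}{\ep\ell}.
\end{equation}
Then $|e(j)|\le e_0$, and we can define
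\[
p_{j,i}=a_i^{e(j)}\quad(1\le i\le\nu),\qquad p_{j,0}=1-\sum_{i\ge1}p_{j,i}.
\]

Choose $x_0$ uniformly in $\{|I-\gamma(0)|<\delta/4\}\times\torus^d$. Given
$x_0,w_0,\dots,w_{j-1}$, let $x_j=X_{(w_0,\dots,w_{j-1})}(x_0)$, and choose
$w_j=i$ with probability $p_{j,i}(x_j)$. Since $p_{j,i}$ vanishes outside
$\OO_i'$, the process is defined for all $j\le K$. The next lemma is the key to
the proof.

\begin{lemma}\label{density}
For every $k\le K$, the law of $x_k$ has density at most $C$ with respect to
Lebesgue measure.
\end{lemma}

\begin{proof}
Fix $y\in A$. Let $W$ be the set of itineraries $w$ of length $k$ with
$y\in X_w(U_w)$. For $w\in W$ put $y_j(w)=X_{w|j}(X_w^{-1}y)$. By
Proposition~\ref{itineraries}\,a), the density of $x_k$ at $y$ is at most
\[
C\sum_{w\in W}\ \prod_{j<k}p_{j,w_j}(y_j(w)).
\]
By Proposition~\ref{itineraries}\,b), each $y_j(w)$ is within $C|\ep|$ of a
point $\hat y_j$ that depends only on $y$ and on the later letters
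$w_{j+1},\dots,w_{k-1}$. (If no word of $W$ ends with these letters, choose
$\hat y_j$ arbitrarily.) The functions $p_{j,i}$ are uniformly Lipschitz, so
the sum is at most
\[
\sum_{w_{k-1}}\cdots\sum_{w_0}\ \prod_{j<k}
\big(p_{j,w_j}(\hat y_j)+C|\ep|\big).
\]
The letter $w_0$ occurs only in the factor $j=0$, and $\hat y_0$ does not
depend on it. Since $\sum_ip_{0,i}=1$, summing over $w_0$ replaces that factor
by $1+(\nu+1)C|\ep|$. The same argument now applies to $w_1$, then to $w_2$,
and so on. The total is $(1+(\nu+1)C|\ep|)^k$, which is bounded because
$k=O(1/|\ep|)$.
\end{proof}

\subsection{Fifth step: averaging, and end of the proof}
The only estimate that takes the place of the analysis of resonances is the
following one. It concerns the unperturbed map, and it is the only use of
{\bf G1}.

\begin{lemma}\label{ergodic}
Let $F:A\to\real^d$ be $C^1$, supported in $\Gamma_3\times\torus^d$, and of
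zero mean in $\vp$ for every $I$. Then
\[
\Big\|\frac1\ell\sum_{m<\ell}F\circ R^{mT}\Big\|_{L^2}^2
\le C\,\frac{1+\log\ell}{\ell}\,\|F\|_{C^1}^2 .
\]
\end{lemma}

\begin{proof}
Let $F_k(I)$ be the Fourier coefficients of $F$ in $\vp$. For $t\ne0$,
\[
\int_A F\cdot(F\circ R^t)\,dx
=\sum_{k\ne0}\int|F_k(I)|^2e^{2\pi it\,k\cdot\omega(I)}\,dI .
\]
Near $\Gamma_3$, the vector fields $Y_k=|k|^{-2}(D^2h)^{-1}k$ are bounded in
$C^1$, uniformly in $k$, and they satisfy $Y_k\cdot\nabla(k\cdot\omega)=1$. An
integration by parts along $Y_k$ bounds the term of index $k$ by
$C|t|^{-1}\int(|F_k|^2+|\nabla F_k|^2)\,dI$. By Parseval's identity, the sum is
at most $C|t|^{-1}\|F\|_{C^1}^2$. To conclude, expand the square in the
statement and use that $R$ preserves Lebesgue measure.
\end{proof}

Define
\[
\bar v_j=\sum_ip_{j,i}v_i,\qquad c_j(I)=\int_{\torus^d}\bar v_j\,d\vp,\qquad
F^{(j)}=\bar v_j-c_j+B .
\]
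These functions depend only on the block that contains $j$. Each $F^{(j)}$
satisfies the hypotheses of Lemma~\ref{ergodic}, with
$\|F^{(j)}\|_{C^0}\le CT$ and $\|F^{(j)}\|_{C^1}\le CT^2$.

We lift the actions to $\real^d$ and add up \eqref{recursion}. Since
$K=O(1/|\ep|)$, we get, uniformly in $k\le K$,
\begin{equation}\label{sum}
I(x_k)=I(x_0)+\ep\sum_{j<k}c_j(I(x_j))+S_k+S_k'+o(1),
\end{equation}
where
\[
S_k=\ep\sum_{j<k}\big(v_{w_j}(x_j)-\bar v_j(x_j)\big),\qquad
S_k'=\ep\sum_{j<k}F^{(j)}(x_j).
\]
The sequence $S_k$ is a martingale with increments $O(\ep)$. Doob's inequality
gives $\mathbb E\max_k|S_k|^2\le CK\ep^2=O(|\ep|)$.

To estimate $S_k'$, consider a block starting at $j$, and write $F=F^{(j)}$. By
\eqref{recursion}, the action varies by $O(|\ep|\ell T)$ during the block.
Hence $x_{j+m}=R^{mT}x_j+O(|\ep|\ell^2T^2)$ for $m<\ell$, and
\[
\frac1\ell\sum_{m<\ell}F(x_{j+m})
=\frac1\ell\sum_{m<\ell}F(R^{mT}x_j)+O(|\ep|\ell^2T^4).
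\]
By Lemma~\ref{density}, the expected norm of the average on the right is at
most $C$ times the $L^2$ norm estimated in Lemma~\ref{ergodic}. There are
$K/\ell$ blocks, and an incomplete block contributes $O(|\ep|\ell T)$ to
$S_k'$. Therefore
\[
\mathbb E\max_k|S_k'|\le
C\Big(T^2\sqrt{\frac{1+\log\ell}{\ell}}+|\ep|\ell^2T^4+|\ep|\ell T\Big).
\]
This tends to $0$, because $\ell\sim|\ep|^{-1/4}$ and $T=O(|\log|\ep||)$.

So for small $\ep$ there is a realization $(x_0,w)$ with
$|S_k|+|S_k'|<\delta/4$ for all $k\le K$. We claim that it satisfies
\begin{equation}\label{follow}
|I(x_k)-\gamma(k/K)|<3\delta/4\qquad\text{for all }k\le K .
\end{equation}
This holds for $k=0$. Suppose that it holds for all $j<k$. Then
$I(x_j)\in\Gamma_1$, so $c_j(I(x_j))=e(j)$ by \eqref{mean}. By
\eqref{velocity},
\[
\ep\sum_{j<k}e(j)=\gamma(k/K)-\gamma(0)+O(\ell/K).
\]
Thus \eqref{sum} gives $|I(x_k)-\gamma(k/K)|\le\delta/4+\delta/4+o(1)$, which
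proves \eqref{follow}.

Put $t_+=KT=O(|\log|\ep||/|\ep|)$. By \eqref{true} and \eqref{follow}, the
orbit of $(w,x_0)$ satisfies $|I(t)-\gamma(t/t_+)|<\delta$ on $[0,t_+]$. In
particular its actions stay in $\Gamma_1$, so it is an orbit of the original
Hamiltonian. This proves Theorem~\ref{path}, and with it
Theorem~\ref{main}. \qed

\section{An example}

The following family is modeled on the example of \cite{DLS16}, where $d=2$.
Take $n=1$ and
\begin{equation}\label{example}
H=h(I)\pm\Big(\frac{p^2}{2}+\cos q-1\Big)
+\ep\cos q\sum_{i=1}^{d+1}a_i\cos2\pi\vp_i+\ep Z(I,\vp,t),
\end{equation}
where $\vp_{d+1}$ stands for $\vp_1+\dots+\vp_d-t$, the $a_i$ are constants,
and $Z$ is any smooth function of period one in $t$.

\begin{prop}
If $a_1,\dots,a_{d+1}$ are non-zero, then for \eqref{example} the set $G$ is
$\{I:\det D^2h(I)\ne0\}$.
\end{prop}

\begin{proof}
The term $Z$ does not contribute to \eqref{potential}. On the separatrix,
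$\cos q^*(t)-1=-2/\cosh^2t$. Put $\omega_{d+1}=\omega_1+\dots+\omega_d-1$. The
Fourier transform of $\cosh^{-2}$ gives
\[
L=\sum_{i=1}^{d+1}A_i\cos2\pi\theta_i,\qquad
A_i=\frac{4\pi^2\omega_i}{\sinh(\pi^2\omega_i)}\,a_i\neq0,
\]
with $A_i=4a_i$ when $\omega_i=0$. Here $\theta_i=\vp_i-\omega_i\tau$ for
$i\le d$, and $\theta_{d+1}=\theta_1+\dots+\theta_d+\tau$. The linear map
$(\tau,\vp)\mapsto\theta$ is invertible. So, for every $I$, the function $L$
has a non-degenerate maximum in $(\tau,\vp)$. At that point
$\partial_\tau^2L<0$, and the reduced function $\mathcal L^*(I,\cdot)$ has a
non-degenerate maximum. Hence {\bf G2} holds.
\end{proof}

For instance, let $h=\frac12\sum\Omega_iI_i^2$ with all $\Omega_i\ne0$. Then
Theorem~\ref{path} applies to every path in $\real^d$, whatever resonant terms
$Z$ contains. This includes paths through $I=0$, where all the frequencies
$\omega_1,\dots,\omega_d$ vanish.

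\end{document}
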